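# Harmonic quasi-isometries without curvature pinching

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quasi-isometry between pinched Hadamard manifolds is within bounded distance of a unique harmonic map. We determine in which dimensions this remains true without a lower bound on the curvature. For Hadamard surfaces of curvature at most −1, we show that the harmonic map exists, is unique, and is a diffeomorphism. In every dimension at least three, we show by explicit examples that both existence and uniqueness fail. We also prove existence in all dimensions under a convexity condition that is weaker than pinching.

**Key words and phrases:** Harmonic maps · Quasi-isometries · Convexity · Harmonic measure · Schoen conjecture

**Mathematics Subject Classification:** Primary: 58E20; Secondary: 53C43 · 53C20 · 31C12

## Introduction

Since the work of Eells–Sampson [ES64], harmonic maps have served as canonical representatives of classes of maps into nonpositively curved spaces. For noncompact spaces, a natural class consists of all maps within bounded distance of a given quasi-isometry. Schoen [Sch93] conjectured that every such class of self-maps of $\mathbb H^2$ contains exactly one harmonic map. Li–Wang [LW98] extended the conjecture to rank one symmetric spaces and proved its uniqueness part.

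Existence was proved for real hyperbolic spaces by Markovic [Mar15, Mar17] and Lemm–Markovic [LM18], and in rank one by Benoist–Hulin [BH17]. Benoist–Hulin then obtained existence and uniqueness for all *pinched* Hadamard manifolds, i.e. those with $-b^2\le K\le -1$ [BH21], and injectivity for pinched surfaces [BH22]. Existence has since been extended to singular targets [SW21], and recently to RCD domains [X26].

All these results require a lower curvature bound on the domain, which supplies uniform gradient estimates and compactness. The statement itself makes sense under the sole assumption $K\le -1$. This paper settles the resulting question: is the lower bound necessary? The answer depends on the dimension.

**Theorem** (Theorem 4.1)**.** *Let $X$ and $Y$ be Hadamard surfaces with $K\le -1$. Every quasi-isometry $X\to Y$ is within bounded distance of a unique harmonic map, and this map is a diffeomorphism.*

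**Theorem** (Theorem 5.1)**.** *For every $n\ge 3$ there are $n$-dimensional Hadamard manifolds $X$ and $Y$ with $K\le -1$ and a quasi-isometry $X\to Y$ that is not within bounded distance of any harmonic map. Moreover, infinitely many harmonic maps $X\to X$ are within bounded distance of the identity.*

A similar dichotomy is known for harmonic functions. Under $K\le-1$, the Dirichlet problem at infinity is solvable on surfaces [Cho84], but Ancona [Anc94] and Borbély [Bor98] found three-dimensional counterexamples. As in those examples, the obstruction here is a strong sideways drift of Brownian motion. Ours are elementary warped products.

Now let us describe the arguments. After recalling standard facts in Section 1, we estimate harmonic measure using convex sets in Section 2, in the spirit of Choi [Cho84] and Anderson [And83]. We introduce there a condition, *convex shadows*, that holds for all surfaces and all pinched manifolds. In Section 3 we show:

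**Theorem** (Theorem 3.1)**.** *Let $X$ and $Y$ be Hadamard manifolds with $K\le -1$ and convex shadows. Every quasi-isometric embedding $X\to Y$ is within bounded distance of a harmonic map.*

Like [BH17, BH21], we solve Dirichlet problems on large balls and examine a point where the solution is farthest from the given map. We replace the gradient estimates at that point by the mean value inequality for a single convex function.

Section 4 contains the most delicate part, uniqueness for surfaces. The proofs in [LW98, BH21] pass to a limit of the manifolds along points where two harmonic maps are nearly farthest apart. Without pinching, the limit of the targets may branch like a tree and the limit maps need not be quasi-isometric. We show instead that a small second variation of the distance forces the segment joining the two maps to slide along itself, by an amount that is a harmonic function on the disk. The topology of the plane then rules out such a function. The counterexamples are constructed in Section 5.

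## 1. Preliminaries

Throughout, $X$ and $Y$ are smooth Hadamard manifolds of dimension at least 2 with sectional curvature $K\le -1$.

### 1.1. Harmonic maps

We use the following classical facts.

**(H1)** If $u$ is a harmonic map into a Hadamard manifold and $\psi$ is convex, then $\psi\circ u$ is subharmonic. In particular $d(u,v)$ is subharmonic for any two harmonic maps $u,v$ into $Y$ [SY79].

**(H2)** (Hamilton [Ham75]) If $\Omega\subset X$ is a closed ball, every smooth map $\partial\Omega\to Y$ extends to a harmonic map $\Omega\to Y$.

**(H3)** (Cheng [Che80]) Let $u$ be a harmonic map into $Y$, defined on a ball $B(x,1)$ of a complete $n$-manifold, with $\mathrm{Ric}\ge -k$ on that ball. If the image of $u$ lies in a ball of radius $R$, then $\|du(x)\|\le C(n,k)R$.

By (H3) and elliptic regularity, a locally uniformly bounded sequence of harmonic maps into $Y$ subconverges locally uniformly to a harmonic map.

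For a closed ball $\Omega$ and an interior point $x$, we denote by $\omega_x^\Omega$ the harmonic measure on $\partial\Omega$. A continuous subharmonic function $\psi$ on $\Omega$ satisfies $\psi(x)\le\int\psi\,d\omega_x^\Omega$.

### 1.2. Coarse geometry

We refer to [BH99, III.H]. The Gromov product is $(a|b)_o=\frac12\big(d(o,a)+d(o,b)-d(a,b)\big)$. There is a universal constant $\delta$ such that, in $X$ and in $Y$,
$$(a|b)_o\ge\min\{(a|e)_o,(e|b)_o\}-\delta,\qquad (a|b)_o\le d(o,[a,b])\le (a|b)_o+\delta.\tag{1}$$

For $c\ge1$, a map $f:X\to Y$ is a *$c$-quasi-isometric embedding* if
$$c^{-1}d(x,x')-c\le d(f(x),f(x'))\le c\,d(x,x')+c.$$
It is a *quasi-isometry* if moreover $Y$ lies in a bounded neighborhood of $f(X)$. A quasi-isometry induces a homeomorphism $\partial f:\partial X\to\partial Y$ of the ideal boundaries, and $x_k\to\xi$ implies $f(x_k)\to\partial f(\xi)$.

By the Morse lemma, $f([z,z'])$ stays uniformly close to $[f(z),f(z')]$. Together with (1), this gives a constant $\kappa=\kappa(c)$ such that
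$$(f(z)|f(z'))_{f(x)}\le c\,(z|z')_x+\kappa.\tag{2}$$

## 2. Convex sets and harmonic measure

In this section we show that distant convex sets have small harmonic measure, regardless of how negative the curvature is.

### 2.1. A bounded subharmonic function

**Lemma 2.1.** *Let $C\subset X$ be nonempty, closed and convex. The function*
$$h_C=\tfrac2\pi\arctan\sinh d(\cdot,C)$$
*is subharmonic, and $0<1-h_C\le 2e^{-d(\cdot,C)}$.*

*Proof.* Let $F=\sinh d(\cdot,C)$. We first show that if $m$ is the midpoint of a segment $[a,b]$ of length $2\varepsilon$, then
$$F(a)+F(b)\ge 2\cosh(\varepsilon)F(m).\tag{3}$$
In the hyperboloid model of $\mathbb H^2$ we have $m=(a+b)/(2\cosh\varepsilon)$. There $F$ is the supremum of $0$ and of the linear forms that define the half-planes containing $C$, so (3) holds.

In general, let $a',b'\in C$ be the points nearest to $a,b$. By Reshetnyak's majorization theorem [Res68], the quadrilateral $abb'a'$ is the image of the boundary of a convex quadrilateral of $\mathbb H^2$, under a 1-Lipschitz map of the filled quadrilateral that is isometric on each side. Applying the case of $\mathbb H^2$ to the side corresponding to $[a',b']$ gives (3).

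Multiply (3) by $\chi(m)$, where $\chi\ge0$ is a test function, and integrate over the unit tangent bundle. Invariance of the Liouville measure moves the second difference onto $\chi$. Letting $\varepsilon\to0$, we find $\Delta F\ge(\dim X)F\ge 2F$ in the sense of distributions.

Since $F$ is locally Lipschitz and $\|\nabla F\|^2\le 1+F^2$,
$$\Delta\arctan F=\frac{\Delta F}{1+F^2}-\frac{2F\|\nabla F\|^2}{(1+F^2)^2}\ge0.$$
Finally, $1-h_C=\frac4\pi\arctan e^{-d(\cdot,C)}$. ∎

### 2.2. Convex shadows

For $o,q\in X$ and $s\ge0$, define the *shadow* $S(o,q,s)=\{y\in X:(y|q)_o\ge s\}$.

**Definition 2.2.** We say that $X$ has *convex shadows*, with constant $A\ge0$, if every nonempty shadow $S(o,q,s)$ is contained in a closed convex set $C$ with $d(o,C)\ge s-A$.

**Proposition 2.3.** *If $\dim X=2$, then $X$ has convex shadows with constant $1$.*

*Proof.* If $s\le1$ take $C=X$. If $s>d(o,q)$ the shadow is empty. Otherwise, let $m\in[o,q]$ be at distance $s-1$ from $o$. Let $C$ be the closed half-plane containing $q$ and bounded by the line orthogonal to $[o,q]$ at $m$. It is convex because two distinct lines meet at most once, and $d(o,C)=s-1$.

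If $y\notin C$, the angle at $m$ between $y$ and $q$ is obtuse. By comparison, $\cosh d(y,q)\ge\cosh d(y,m)\cosh d(m,q)$, so that $d(y,q)\ge d(y,m)+d(m,q)-\log4$. Hence $(y|q)_o\le s-1+\log2<s$. ∎

**Remark 2.4.** Pinched manifolds also have convex shadows. The union of the segments from $q$ to the points of $S(o,q,s)$ is uniformly quasiconvex, and by (1) it is at distance at least $s$ from $o$. Its convex hull lies in a uniform neighborhood of it by [And83, Bow94].

**Proposition 2.5.** *If $X$ has convex shadows with constant $A$, then for every closed ball $\Omega$, every interior point $x$, and all $q$ and $s$,*
$$\omega_x^\Omega\big(S(x,q,s)\big)\le 2e^{A-s}.$$

*Proof.* With $C$ as in Definition 2.2, Lemma 2.1 gives $1-2e^{A-s}\le h_C(x)\le\int h_C\,d\omega_x^\Omega\le1-\omega_x^\Omega(C)$. ∎

## 3. Existence

**Theorem 3.1.** *Assume that $X$ and $Y$ have convex shadows with constant $A$, and let $f:X\to Y$ be a $c$-quasi-isometric embedding. There is a harmonic map $u:X\to Y$ such that $\sup d(u,f)$ is bounded by a constant depending only on $c$ and $A$.*

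We may assume that $f$ is smooth. Indeed, let $(\chi_i)$ be a smooth locally finite partition of unity with $\chi_i$ supported in a ball $B(x_i,1)$, and replace $f(x)$ by the center of mass of the points $f(x_i)$ with weights $\chi_i(x)$ [Kar77]. The new map is smooth and within $2c$ of $f$.

The theorem then follows from the next proposition, by exhausting $X$ with balls and using (H2) and (H3).

**Proposition 3.2.** *Let $\Omega=\overline B(x_0,N)$ and let $u:\Omega\to Y$ be harmonic with $u=f$ on $\partial\Omega$. Then $\rho:=\max_\Omega d(u,f)$ is bounded in terms of $c$ and $A$.*

*Proof.* Choose $s$ and then $R$ so that
$$2\exp\Big(A-\frac{s-2\delta-\kappa}{c}\Big)=\frac1{4c^2},\qquad R=2c(3s+A+c)+1.$$
We may assume $\rho\ge R$. Let $x$ be a point where the maximum is attained, and put $o=f(x)$ and $q=u(x)$.

*Case 1: $d(x,\partial\Omega)\le R$.* For $z\in\partial\Omega$ we have $(z|x_0)_x\ge\frac12(d(x,z)-R)$. By Proposition 2.5,
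$$\omega_x^\Omega\{z:d(x,z)\ge R+2\tau\}\le2e^{A-\tau}\qquad(\tau\ge0).$$
Since $d(u,o)$ is subharmonic,
$$\rho\le\int d(f(z),f(x))\,d\omega_x^\Omega(z)\le c+c\,(R+4e^A).$$

*Case 2: $B=\overline B(x,R)$ is contained in $\Omega$.* We show that this case does not occur. As $(y|o)_q+(y|q)_o=\rho$, we have
$$S(q,o,\rho-s)=\{y\in Y:(y|q)_o\le s\}.$$
Let $C$ be a closed convex set containing this shadow, with $d(q,C)\ge\rho-s-A$. Note that $o\in C$. Hence for every $z\in\partial B$,
$$d(u(z),C)\le d(u(z),o)\le\rho+cR+c.\tag{4}$$

Call $z\in\partial B$ *bad* if $(f(z)|q)_o>s-\delta$. Any two bad points satisfy $(z|z')_x\ge(s-2\delta-\kappa)/c$, by (1) and (2). The bad points therefore lie in a single shadow, and their harmonic measure $p$ is at most $1/(4c^2)$.

We claim that if $z$ is not bad, then
$$d(u(z),C)\le\rho-R/c+c+2s.\tag{5}$$
The right-hand side is positive, so we may assume $u(z)\notin C$. Then $(u(z)|q)_o>s$, and (1) forces $(u(z)|f(z))_o\le s$. Now (5) follows from the identity
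$$d(u(z),o)=d(u(z),f(z))-d(f(z),o)+2(u(z)|f(z))_o.$$

The function $d(u,C)$ is subharmonic. Integrating (4) and (5) against $\omega_x^B$ gives
$$\rho-s-A\le\rho+c+2s-(1-p)\frac Rc+p\,cR\le\rho+c+2s-\frac R{2c}.$$
This contradicts the choice of $R$. ∎

## 4. Surfaces

In this section we prove:

**Theorem 4.1.** *Assume $\dim X=\dim Y=2$. Every quasi-isometry $X\to Y$ is within bounded distance of a unique harmonic map, and this map is a diffeomorphism.*

Existence follows from Theorem 3.1 and Proposition 2.3. In §4.1 we transfer the remaining assertions to the unit disk $\mathbb D$. In §4.2 we study the preimages of half-planes and prove injectivity. Uniqueness is proved in §4.3 and §4.4.

We equip $\mathbb D$ with the Poincaré distance $d_P$ of curvature $-1$. Lipschitz constants of maps on $\mathbb D$ refer to $d_P$. We will use Lindelöf's maximum principle: a bounded subharmonic function on a Jordan domain is nonpositive if its boundary values are nonpositive at all but one point.

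### 4.1. Uniformization

By Lemma 2.1, $X$ carries a nonconstant bounded subharmonic function. Hence there is a conformal diffeomorphism $\Phi:X\to\mathbb D$.

**Lemma 4.2.** *The map $\Phi$ extends to a homeomorphism $X\cup\partial X\to\overline{\mathbb D}$.*

*Proof.* We use the following classical estimate [FRW85]: for a continuum $E\subset\mathbb D\setminus\{0\}$, the harmonic measure of $E$ at $0$ in $\mathbb D\setminus E$ is at least $c_0\operatorname{diam}E$. Here $c_0>0$ is universal and the diameter is Euclidean.

Let $x_0=\Phi^{-1}(0)$ and $\xi\in\partial X$. Let $H_s$ be the far half-plane bounded by the line orthogonal to the ray $[x_0,\xi)$ at distance $s$ from $x_0$. Every sequence converging to $\xi$ eventually lies in $H_s$. By Lemma 2.1, any segment of $H_s$ has harmonic measure at most $2e^{-s}$ at $x_0$. Thus $\operatorname{diam}\Phi(H_s)\le2e^{-s}/c_0$, and $\Phi$ has a limit at $\xi$. The extension is continuous and maps $\partial X$ onto $\partial\mathbb D$.

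Suppose that $\Phi(\xi)=\Phi(\xi')=\zeta$ with $\xi\ne\xi'$, and let $\ell$ be the line joining $\xi$ and $\xi'$. Then $\Phi(\ell)\cup\{\zeta\}$ is a Jordan curve whose interior is the image of one side of $\ell$. If $C$ is the closure of the other side, $h_C\circ\Phi^{-1}$ contradicts Lindelöf's principle. The extension is therefore injective. ∎

**Definition 4.3.** A harmonic map $\mathbb D\to Y$ is *admissible* if it is Lipschitz and extends continuously to a map $\overline{\mathbb D}\to Y\cup\partial Y$ that restricts to a homeomorphism $\partial\mathbb D\to\partial Y$.

Precomposition with an automorphism of $\mathbb D$ preserves admissibility and the Lipschitz constant.

**Lemma 4.4.** *If $u:X\to Y$ is a harmonic quasi-isometry, then $u\circ\Phi^{-1}$ is admissible.*

*Proof.* Harmonicity is conformally invariant, and the boundary condition follows from Lemma 4.2. By the Ahlfors–Schwarz lemma, $\Phi^{-1}$ is 1-Lipschitz. So $u\circ\Phi^{-1}$ maps unit balls to sets of uniformly bounded diameter, and (H3) applied on $\mathbb D$ shows that it is Lipschitz. ∎

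It remains to show that admissible maps are diffeomorphisms (Proposition 4.6), and that two admissible maps within bounded distance coincide (Proposition 4.10).

### 4.2. Half-planes

**Lemma 4.5.** *Let $\psi\ge0$ be continuous and subharmonic on $\mathbb D$, with $\psi(z)\le M(1+d_P(0,z))$. Let $E\subset\partial\mathbb D$ be a closed set covered by two Euclidean disks of radius $\eta\le\frac1{10}$ centered on $\partial\mathbb D$. If $\psi$ vanishes near every point of $\partial\mathbb D\setminus E$, then*
$$\psi(0)\le C_0M\eta\log(1/\eta),$$
*where $C_0$ is universal.*

*Proof.* Extended by zero, $\psi$ is subharmonic on $\mathbb C\setminus E$. Remove from $\mathbb D$ the two closed disks of radius $2\eta$ with the given centers, and call the result $G$.

For $z\in\overline G$, apply the mean value inequality on the Euclidean disk of radius $\eta$ about $z$. On $\mathbb D$ we have $\psi(w)\le M\big(1+\log\frac2{1-|w|}\big)$, and the part of that disk where $0<1-|w|\le\tau\eta$ has area $O(\tau\eta^2)$. Thus $\psi=O(M\log(1/\eta))$ on $\overline G$.

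Let $\omega$ be the harmonic measure in $\mathbb D$ of the part of $\partial\mathbb D$ within $4\eta$ of the two centers. It is bounded below by a universal positive constant on $\partial G\cap\mathbb D$, and $\omega(0)=O(\eta)$. Since $\psi=0$ on $\partial G\cap\partial\mathbb D$, the maximum principle on $G$ concludes the proof. ∎

For a line $\ell\subset Y$, let $\beta_\ell$ be a signed distance to $\ell$. It is smooth and 1-Lipschitz, and its Hessian vanishes along $\ell$. Its positive and negative parts $\beta_\ell^\pm$ are distances to half-planes, hence convex.

Given an admissible map $u$, the endpoints of $\ell$ correspond to two points of $\partial\mathbb D$. They bound open arcs $I^+$ and $I^-$, labelled so that $\pm\beta_\ell\circ u>0$ near every point of $I^\pm$. We denote by $\gamma_\ell$ the geodesic of $\mathbb D$ joining these two points.

The next proof is an adaptation of Kneser's argument [Kne26].

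**Proposition 4.6.** *An admissible map $u$ is a diffeomorphism.*

*Proof.* Let $\ell$ be any line and $g=\beta_\ell\circ u$. We first show that $\{g>0\}$ is connected. If $W$ is a component of this set, then $g\mathbf 1_W$ is Lipschitz and subharmonic. If $W$ accumulated at no point of $I^+$, this function would vanish near all but two points of $\partial\mathbb D$. Moving a point of $W$ to $0$ and letting $\eta\to0$ in Lemma 4.5 would give a contradiction. So every component accumulates on $I^+$. Since $I^+$ has a connected one-sided neighborhood on which $g>0$, there is only one component. Likewise $\{g<0\}$ is connected.

Suppose that $du(z_0)$ is singular. Choose $\ell$ through $u(z_0)$ with tangent line containing the image of $du(z_0)$. Then $g$ and $dg$ vanish at $z_0$.

Since $u$ is harmonic, $\Delta g=\operatorname{tr}\operatorname{Hess}\beta_\ell(du,du)=Vg$ for a smooth function $V$. As $g\not\equiv0$, the Hartman–Wintner theorem [HW53] gives
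$$g(z)=\operatorname{Re}\big(a(z-z_0)^k\big)+o(|z-z_0|^k),\qquad a\ne0,\quad k\ge2.$$
There are thus four short rays from $z_0$, in cyclic order, on which $g$ has alternating signs. Joining the two positive rays within $\{g>0\}$ produces a Jordan curve that separates the two negative rays. This contradicts the connectedness of $\{g<0\}$.

Hence $u$ is a local diffeomorphism. Being proper, it is a covering of $Y$, and therefore a diffeomorphism. ∎

**Lemma 4.7.** *Let $u,v$ be $L$-Lipschitz admissible maps with $d(u,v)\le D$, and let $\varepsilon>0$. There is $R=R(L,D,\varepsilon)$ such that, for every line $\ell$ and every $z\in\mathbb D$,*
$$\beta_\ell(u(z))\le-\varepsilon\ \text{ and }\ \beta_\ell(v(z))\ge\varepsilon\quad\Longrightarrow\quad d_P(z,\gamma_\ell)\le R.$$

*Proof.* The two maps have the same boundary values, so they define the same arcs $I^\pm$. We may assume $z=0$.

If $\gamma_\ell$ is far from $0$, one of these arcs is short. If it is $I^+$, apply Lemma 4.5 to $\psi=\beta_\ell^+\circ v$ with $E=\overline{I^+}$. This function satisfies $\psi\le D+L\,d_P(0,\cdot)$ and $\psi(0)\ge\varepsilon$, which bounds the length of $I^+$ from below. If the short arc is $I^-$, use $\beta_\ell^-\circ u$. ∎

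### 4.3. Second variation and sliding segments

We now extract a real-valued harmonic function from two distinct admissible maps.

**Proposition 4.8.** *Let $u,v$ be $L$-Lipschitz admissible maps with $0<D:=\sup d(u,v)<\infty$. There are a constant $R$ and an $L$-Lipschitz harmonic function $h:\mathbb D\to\mathbb R$ with the following property:*

$(\ast)$ *For every $z_0\in\mathbb D$, the component of $\{|h-h(z_0)|<D/4\}$ containing $z_0$ lies within distance $R$ of a geodesic.*

*Proof.* Precompose $u$ and $v$ with the same sequence of automorphisms of $\mathbb D$, obtaining maps $u_j,v_j$ such that $\rho_j=d(u_j,v_j)$ satisfies $\rho_j(0)\to D$. Let $\sigma_z^j=[u_j(z),v_j(z)]$.

*Step 1: the motion orthogonal to the segments is small.* The functions $D-\rho_j$ are nonnegative, superharmonic and uniformly Lipschitz, and they tend to $0$ at the origin. By the mean value inequality, $\rho_j\to D$ locally uniformly. For every test function $\chi$,
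$$\int\chi\,\Delta\rho_j=\int(\rho_j-D)\,\Delta\chi\longrightarrow0.\tag{6}$$

Let $a,b$ be tangent vectors at the ends of a segment of length $\rho>0$ in $Y$. Let $J$ be the Jacobi field whose end values are their normal components $a^\perp,b^\perp$. The second variation formula and $K\le-1$ give
$$\operatorname{Hess}d\,\big((a,b),(a,b)\big)\ge\int_0^\rho\big(\|J'\|^2+\|J\|^2\big)\ge\tanh(\rho/2)\big(\|a^\perp\|^2+\|b^\perp\|^2\big).$$
The last inequality is the computation in curvature $-1$; see [SY79], and [GLM18, §3.3] for explicit formulas.

For an orthonormal frame $(e_1,e_2)$ of $\mathbb D$, put
$$P_j=\sum_i\big(\|du_j(e_i)^\perp\|^2+\|dv_j(e_i)^\perp\|^2\big).$$
Since $(u_j,v_j)$ is harmonic, $\Delta\rho_j\ge\tanh(\rho_j/2)P_j$. By (6), $P_j\to0$ in $L^1_{\mathrm{loc}}$.

*Step 2: in the limit, the segment slides along itself.* Fix a nonprincipal ultrafilter and take all limits in $j$ along it. The ultralimit $Y_\infty$ of $(Y,u_j(0))$ is a CAT(0) space [BH99, II.3]. We obtain $L$-Lipschitz maps $u_\infty,v_\infty:\mathbb D\to Y_\infty$. The limit of $\sigma_z^j$ is the segment $\sigma_z=[u_\infty(z),v_\infty(z)]$, of length $D$. Let $w(z,s)$ be its point at distance $s$ from $u_\infty(z)$.

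We claim that *an interior point $m=w(z_0,s)$ of $\sigma_{z_0}$ belongs to $\sigma_z$ for all $z$ near $z_0$.*

Write $m=\lim m_j$ with $m_j\in\sigma_{z_0}^j$, and set $\varphi_j(z)=d(m_j,\sigma_z^j)$. This function is $L$-Lipschitz by convexity of the distance, and $\varphi_j(z_0)=0$. Let $B$ be a ball about $z_0$ of radius $r$, with $3Lr<\min(s,D-s)$. For $z\in B$ and large $j$, the point of $\sigma_z^j$ nearest to $m_j$ is an interior point.

Where $\varphi_j$ is positive and differentiable, the first variation formula therefore involves only the normal velocity of that point. The norm of a Jacobi field is convex, so this normal velocity is bounded by the larger of the normal velocities of the two ends. Also $\nabla\varphi_j=0$ almost everywhere on $\{\varphi_j=0\}$. Hence $\|\nabla\varphi_j\|^2\le P_j$ almost everywhere on $B$.

By Step 1 and the uniform Lipschitz bound, $\varphi_j\to0$ uniformly on $B$. This proves the claim.

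*Step 3: the amount of sliding is harmonic.* Keep $m$ as above. The functions $d(u_\infty,m)$ and $d(v_\infty,m)$ are locally uniform limits of subharmonic functions, hence subharmonic. By Step 2 their sum is $D$ near $z_0$, so both are harmonic there.

If $m'$ is another interior point of $\sigma_{z_0}$, then $|d(u_\infty,m)-d(u_\infty,m')|=d(m,m')$ near $z_0$. The differential of $d(u_\infty,m)$ near $z_0$ is therefore independent of $m$. Since $m$ remains an interior point of nearby segments, these local differentials glue together.

As $\mathbb D$ is simply connected, there is an $L$-Lipschitz harmonic function $h$ such that, for every $z_0$ and every $s\in(0,D)$,
$$w\big(z,\,s-h(z)+h(z_0)\big)=w(z_0,s)\tag{7}$$
for $z$ near $z_0$.

Let $U$ be the component in $(\ast)$, and let $s\in\{D/4,3D/4\}$. On $U$, the parameter $s-h(z)+h(z_0)$ stays in $(0,D)$. The set of $z\in U$ where (7) holds is closed by continuity and open by the local statement. So (7) holds on all of $U$.

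*Step 4: proof of $(\ast)$.* Let $\ell_j$ be the line orthogonal to $\sigma_{z_0}^j$ at its midpoint, with $\beta_j=\beta_{\ell_j}$ positive at $v_j(z_0)$. Fix $z\in U$.

By (7), the segment $\sigma_z^j$ contains points $p_j^-$ and $p_j^+$, in this order from $u_j(z)$, converging to $w(z_0,D/4)$ and $w(z_0,3D/4)$. Thus $\beta_j(p_j^\pm)\to\pm D/4$. Convexity of $\beta_j^\pm$ along $\sigma_z^j$ then gives
$$\beta_j(u_j(z))\le-D/5,\qquad\beta_j(v_j(z))\ge D/5$$
for all $j$ in a set belonging to the ultrafilter. For these $j$, Lemma 4.7 applied to $u_j,v_j$ gives $d_P(z,\gamma_{\ell_j})\le R$, where $R=R(L,D,D/5)$.

This applies in particular to $z=z_0$, so the geodesics $\gamma_{\ell_j}$ converge to a geodesic $\gamma$. Every $z\in U$ is within distance $R$ of $\gamma$. ∎

### 4.4. Uniqueness

**Lemma 4.9.** *No Lipschitz harmonic function on $\mathbb D$ satisfies $(\ast)$.*

*Proof.* Suppose that $h=\operatorname{Re}F$ does, with $F$ holomorphic. The hyperbolic norm of $dh$ is $\frac12(1-|z|^2)|F'(z)|$. Its infimum is $0$: either $F'$ vanishes somewhere, or $\min_{|z|=r}|F'|\le|F'(0)|$ for all $r<1$.

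Move the points of a minimizing sequence to the origin, subtract constants, and extract a locally uniform limit $h_\infty$. This is a Lipschitz harmonic function with $h_\infty(0)=0$ and $dh_\infty(0)=0$.

Let $U$ be the component of $\{|h_\infty|<D/4\}$ containing $0$. A compact path in $U$ starting at $0$ eventually lies in the corresponding components of the approximating functions. After extracting a limit of the geodesics given by $(\ast)$, we see that $U$ lies in the closed $R$-neighborhood $N$ of a geodesic $\gamma$. In particular $h_\infty$ is not constant.

The zero set of $h_\infty$ is a locally finite graph with no free ends, and it has no cycles by the maximum principle. At least four edges leave the critical point $0$. They extend to four proper rays that meet only at $0$. These rays lie in $U\subset N$, so each converges to an endpoint of $\gamma$.

Two of the rays converge to the same endpoint $\zeta$. Together with $\zeta$ they bound a Jordan domain $G$, which is contained in the lens $N$. Every point of $G$ is within distance $R+1$ of the complement of $N$, hence within distance $R+1$ of one of the two rays. As $h_\infty$ is Lipschitz and vanishes on the rays, it is bounded on $G$. Lindelöf's principle gives $h_\infty=0$ on $G$, so $h_\infty$ is constant, a contradiction. ∎

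Proposition 4.8 and Lemma 4.9 together give:

**Proposition 4.10.** *Two admissible maps within bounded distance of each other are equal.*

With Lemma 4.4 and Proposition 4.6, this completes the proof of Theorem 4.1.

## 5. Higher dimensions

In this section we construct the counterexamples. Existence fails even if the distance to $f$ is allowed to grow at a small linear rate.

**Theorem 5.1.** *For every $n\ge3$ there are $n$-dimensional Hadamard manifolds $X,Y$ with $K\le-1$, a quasi-isometric homeomorphism $f:X\to Y$, and a point $x_0\in X$ such that:*

1. *Every harmonic map $u:X\to Y$ satisfies $\displaystyle\limsup_{x\to\infty}\frac{d(u(x),f(x))}{d(x,x_0)}\ge1$.*
2. *For every $k\geq 2$ there is a harmonic map $v:X\to X$ with $k-1\le\sup d(v,\mathrm{id})\le k$.*

### 5.1. The manifolds

For a Hadamard manifold $(Z,g)$ of dimension $m$, let $\mathcal C(Z)$ be $\mathbb R\times Z$ with the metric $dt^2+e^{2t}g$. By the warped product formulas [BO69], $\mathcal C(Z)$ is a Hadamard manifold with $K\le-1$, the function $t$ is convex, and
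$$\Delta=\partial_t^2+m\,\partial_t+e^{-2t}\Delta_Z.$$
Over each line of $Z$ lies a totally geodesic hyperbolic plane. In the coordinate $y=e^{-t}$, the distance is therefore given by
$$\cosh d\big((y_1,z_1),(y_2,z_2)\big)=\frac{d_Z(z_1,z_2)^2+y_1^2+y_2^2}{2y_1y_2}.\tag{8}$$

Let $m=n-1\ge2$ and $\varphi(r)=\sinh(r+r^3)$. Let $Z$ and $Z'$ be $\mathbb R^m$ with the metrics
$$g=dr^2+\varphi(r)^2g_{S^{m-1}},\qquad g'=(1+r^2)^2g.$$

A smooth rotationally symmetric metric is nonpositively curved when its warping function is convex in arclength. This holds for $g$. For $g'$, the derivative of the warping function with respect to arclength is
$$\varphi'+2\,\frac{\varphi}{r}\,\frac{r^2}{1+r^2},$$
which is increasing. Both metrics are complete. We set $X=\mathcal C(Z)$ and $Y=\mathcal C(Z')$, and let $x_0$ be the point $t=r=0$.

### 5.2. The quasi-isometry

Define $f:X\to Y$ by
$$f(y,z)=\big(y\,(1+r(z)+y)^2,\ z\big).$$

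**Lemma 5.2.** *The map $f$ is a homeomorphism and a quasi-isometry.*

*Proof.* The first assertion is clear. Take two points $(y_i,z_i)$ and put $r_i=r(z_i)$, $r_*=\max r_i$ and $h_i=1+r_i+y_i$, ordered so that $h_1\ge h_2$. Let $d_Z$ and $d_{Z'}$ denote the two distances between $z_1$ and $z_2$. We have
$$\tfrac1{16}(1+r_*^2)\,d_Z\le d_{Z'}\le(1+r_*^2)\,d_Z.\tag{9}$$
The upper bound holds because the $Z$-geodesic stays in $\{r\le r_*\}$. For the lower bound, note that $d_Z\le2r_*$. So any path from the outer point to the other one stays in $\{r\ge r_*/2\}$ for $Z$-length at least $d_Z/4$.

Put $\Sigma=d_Z+y_1+y_2$ and $\Sigma'=d_{Z'}+y_1h_1^2+y_2h_2^2$. Note that $h_1-h_2\le\Sigma\le2h_1$. We claim that $\Sigma'$ is comparable to $h_1^2\Sigma$, up to universal constants. The bound $\Sigma'\le h_1^2\Sigma$ follows from (9). For the reverse bound there are two cases.

- If $\Sigma\le h_1/4$, then $h_2$ and $1+r_1$ are at least $3h_1/4$, and the bound holds term by term.
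- If $\Sigma>h_1/4$, one of $d_Z,y_1,y_2$ is at least $h_1/12$. Since $d_{Z'}\ge d_Z^3/64$ and $y_ih_i^2\ge y_i^3$, the quantity $\Sigma'$ is at least a universal multiple of $h_1^3\ge\frac12h_1^2\Sigma$.

Let $d_X$ be the distance between the two points and $d_Y$ the distance between their images. By (8) and the claim,
$$d_X=\log\frac{\Sigma^2}{y_1y_2}+O(1),\qquad d_Y=d_X+2\log\frac{h_1}{h_2}+O(1).$$
Finally $1\le h_1/h_2\le1+\Sigma/y_2\le2\Sigma^2/(y_1y_2)$. Therefore $d_X-O(1)\le d_Y\le3d_X+O(1)$. ∎

### 5.3. A barrier on a slab

Let
$$\alpha(r)=\varphi(r)^{1-m}\int_0^r\varphi^{m-1}.$$
The function $\varphi^{m-1}$ is increasing, with logarithmic derivative at least $1+3r^2$. This is where we use $m\ge2$. It follows that
$$\alpha(r)\le2\varphi(r)^{1-m}\int_{r/2}^r\varphi^{m-1}\le\frac{2}{1+3r^2/4}.$$
Thus $G(r)=\int_r^\infty\alpha$ defines a smooth positive function on $Z$ that tends to $0$ at infinity and satisfies $\Delta_ZG=-1$.

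On the slab $\mathcal S=\{|t|\le1\}\subset X$, put
$$W=t^2+e^2(2+2m)\,G.$$
Then $W>0$ and $\Delta W\le0$ on $\mathcal S$, and $W\ge1$ on $\partial\mathcal S$. Moreover $W(0,z)\to0$ as $z\to\infty$. The maximum principle gives at once:

**Lemma 5.3.** *Let $\Omega\subset X$ be open with $\Omega\cap\mathcal S$ bounded, and let $T$ be continuous on $\overline\Omega$ and subharmonic in $\Omega$. Let $a\le b$. If $T\le b$ on $\overline\Omega\cap\mathcal S$ and $T\le a$ on $\partial\Omega\cap\mathcal S$, then*
$$T\le a+(b-a)W\quad\text{on }\Omega\cap\mathcal S.$$

### 5.4. Proof of Theorem 5.1

(1) On $\mathcal S$ we have
$$t\circ f=-2\log(1+r)+O(1),\qquad d(\cdot,x_0)=2\log(1+r)+O(1),$$
the latter by (8). Suppose that $u$ is harmonic and that the upper limit in the statement is less than $1$. Since $t$ is convex and 1-Lipschitz on $Y$, the function $T=t\circ u$ is subharmonic and tends to $-\infty$ uniformly on $\mathcal S$ as $r\to\infty$.

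Let $b=\max_{\mathcal S}T$. For any $a\le b$, Lemma 5.3 with $\Omega=\{r<N\}$ and $N\to\infty$ gives $T\le a+(b-a)W$ on $\mathcal S$. At a point where $W<1$, letting $a\to-\infty$ gives a contradiction.

(2) By (H2), let $v_N:\overline B(x_0,N)\to X$ be harmonic with boundary values $(t,z)\mapsto(t-k,z)$. The function $d(v_N,\mathrm{id})$ is subharmonic and equal to $k$ on the boundary, so it is at most $k$. By (H3), a subsequence converges to a harmonic map $v:X\to X$ with $d(v,\mathrm{id})\le k$.

Lemma 5.3 applies to $T=t\circ v_N$ with $a=1-k$ and $b=1+k$. In the limit,
$$t\circ v\le1-k+2kW\quad\text{on }\mathcal S.$$
Evaluating at $(0,z)$ and letting $z\to\infty$ shows that $\sup d(v,\mathrm{id})\ge k-1$. ∎

## References

- [Anc94] A. Ancona. Convexity at infinity and Brownian motion on manifolds with unbounded negative curvature. *Rev. Mat. Iberoamericana* 10, 1994.
- [And83] M. T. Anderson. The Dirichlet problem at infinity for manifolds of negative curvature. *J. Differential Geom.* 18, 1983.
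- [BH99] M. Bridson and A. Haefliger. *Metric spaces of non-positive curvature.* Springer, 1999.
- [BH17] Y. Benoist and D. Hulin. Harmonic quasi-isometric maps between rank one symmetric spaces. *Ann. of Math.* 185, 2017.
- [BH21] Y. Benoist and D. Hulin. Harmonic quasi-isometric maps II: negatively curved manifolds. *J. Eur. Math. Soc.* 23, 2021.
- [BH22] Y. Benoist and D. Hulin. Harmonic quasi-isometries of pinched Hadamard surfaces are injective. *Tunis. J. Math.* 4, 2022.
- [BO69] R. Bishop and B. O'Neill. Manifolds of negative curvature. *Trans. Amer. Math. Soc.* 145, 1969.
- [Bor98] A. Borbély. The nonsolvability of the Dirichlet problem on negatively curved manifolds. *Differential Geom. Appl.* 8, 1998.
- [Bow94] B. Bowditch. Some results on the geometry of convex hulls in manifolds of pinched negative curvature. *Comment. Math. Helv.* 69, 1994.
- [Che80] S.-Y. Cheng. Liouville theorem for harmonic maps. *Proc. Sympos. Pure Math.* 36, 1980.
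- [Cho84] H. I. Choi. Asymptotic Dirichlet problems for harmonic functions on Riemannian manifolds. *Trans. Amer. Math. Soc.* 281, 1984.
- [ES64] J. Eells and J. H. Sampson. Harmonic mappings of Riemannian manifolds. *Amer. J. Math.* 86, 1964.
- [FRW85] C. FitzGerald, B. Rodin, and S. Warschawski. Estimates of the harmonic measure of a continuum in the unit disk. *Trans. Amer. Math. Soc.* 287, 1985.
- [GLM18] J. Gaster, B. Loustau, and L. Monsaingeon. Computing discrete equivariant harmonic maps. arXiv:1810.11932, 2018.
- [Ham75] R. Hamilton. *Harmonic maps of manifolds with boundary.* Lecture Notes in Math. 471, 1975.
- [HW53] P. Hartman and A. Wintner. On the local behavior of solutions of non-parabolic partial differential equations. *Amer. J. Math.* 75, 1953.
- [Kar77] H. Karcher. Riemannian center of mass and mollifier smoothing. *Comm. Pure Appl. Math.* 30, 1977.
- [Kne26] H. Kneser. Lösung der Aufgabe 41. *Jahresber. Deutsch. Math.-Verein.* 35, 1926.
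- [LM18] M. Lemm and V. Markovic. Heat flows on hyperbolic spaces. *J. Differential Geom.* 108, 2018.
- [LW98] P. Li and J. Wang. Harmonic rough isometries into Hadamard space. *Asian J. Math.* 2, 1998.
- [Mar15] V. Markovic. Harmonic maps between 3-dimensional hyperbolic spaces. *Invent. Math.* 199, 2015.
- [Mar17] V. Markovic. Harmonic maps and the Schoen conjecture. *J. Amer. Math. Soc.* 30, 2017.
- [Res68] Yu. G. Reshetnyak. Inextensible mappings in a space of curvature no greater than $K$. *Siberian Math. J.* 9, 1968.
- [Sch93] R. Schoen. The role of harmonic mappings in rigidity and deformation problems. In *Complex geometry (Osaka, 1990)*, Dekker, 1993.
- [SW21] H. Sidler and S. Wenger. Harmonic quasi-isometric maps into Gromov hyperbolic CAT(0)-spaces. *J. Differential Geom.* 118, 2021.
- [SY79] R. Schoen and S.-T. Yau. Compact group actions and the topology of manifolds with nonpositive curvature. *Topology* 18, 1979.
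- [X26] Harmonic representatives of quasi-isometric maps into non locally compact CAT(0) spaces. arXiv:2612.20694, 2026.
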